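\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Xv}{\overline{\mathcal X}_{\mathrm{val}}}
\newcommand{\Xl}{\overline{\mathcal X}_{\mathrm{len}}}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\tM}{\widetilde M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
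\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Harmonic 1-forms and compactifications in higher rank]{Multivalued harmonic 1-forms, harmonic norms, and the Morgan--Shalen compactification in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Taubes' compactification of the moduli space of flat $\SL_2(\C)$ connections to every complex semisimple group $G$ and to closed manifolds of every dimension. The main analytic result is a H\"older estimate for the normalized Higgs field that is independent of the energy. We prove that the Morgan--Shalen compactification by valuations maps continuously onto the analytic one. For simply connected $G$, we show that the compactification by length functions has this property on all manifolds exactly when $G$ is a product of copies of $\SL_2(\C)$. The case of $\SL_2(\C)$ in dimension three is a theorem of He, Wentworth and Zhang.
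\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and put $\Gamma=\pi_1(M)$. Let $G$ be a connected complex semisimple group, with maximal compact subgroup $K$, Cartan decomposition $\mathfrak k\oplus\fp$, maximal abelian subspace $\fa\subset\fp$ and Weyl group $W$. The character variety $\cX$ is the space of conjugacy classes of completely reducible representations $\Gamma\to G$. By \cite{Cor,Don}, it is homeomorphic to the moduli space $\cM$ of solutions of
\begin{equation}\label{eq:main}
F_A+\tfrac12[\phi,\phi]=0,\qquad d_A\phi=0,\qquad d_A^*\phi=0,
\end{equation}
where $A$ is a connection on a principal $K$--bundle and $\phi$ is a $1$--form with values in the associated $\fp$--bundle. The Riemann--Hilbert correspondence sends $(A,\phi)$ to the monodromy of $A-\phi$.

For $G=\SL_2(\C)$ and $n=3$, Taubes \cite{Tau1} showed that divergent sequences in $\cM$ subconverge, after rescaling, to $\mathbb Z/2$ harmonic $1$--forms. He, Wentworth and Zhang \cite[Thm.\ 1.1]{HWZ} proved that the Riemann--Hilbert correspondence extends to a continuous surjection from the Morgan--Shalen compactification onto the resulting analytic compactification. This article treats all $G$ and all $n$.

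The first task is to construct the analytic compactification. The field $\phi$ defines a gauge invariant section $[\phi]$ of the bundle of metric spaces $\mathcal B=(T^*M\otimes\fp)/K$. The commuting tuples form the subbundle $(T^*M\otimes\fa)/W$. The \emph{$W$--valued harmonic $1$--forms} of Definition \ref{def:harm} are sections of this subbundle.

\begin{theorem}\label{thm:A}
There are constants $\alpha=\alpha(n,G)>0$ and $C=C(M,g,G)$ such that every solution of \eqref{eq:main} satisfies, with $R=1+\|\phi\|_{L^2}$,
$$\big\|[\phi]/R\big\|_{C^\alpha}\le C,\qquad \|\nabla_A\phi\|_{C^0}+\|F_A\|_{C^0}\le CR^{2-\alpha}.$$
For any sequence of solutions with $R_i\to\infty$, a subsequence of $[\phi_i]/R_i$ converges uniformly on $M$ to a $W$--valued harmonic $1$--form $v$ with $\|v\|_{L^2}=1$. Outside a closed set of Hausdorff dimension at most $n-2$, the form $v$ is locally represented by a closed and coclosed $\fa$--valued $1$--form.
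\end{theorem}

Adding these limits to $\cM$ gives a compact space $\BM$ (Definition \ref{def:BM}).

There are two natural algebraic compactifications to compare with $\BM$. The space $\Xl$ records the growth of the eigenvalues of each $\rho(\gamma)$. It is Parreau's compactification \cite{Par2}, and for $\SL_2(\C)$ it is the one used in \cite{HWZ}. The space $\Xv$ comes from applying the construction of Morgan and Shalen \cite{MS} to all integer polynomials in the traces, and its boundary points are valuations. Both are defined in Section \ref{sec:alg}.

\begin{theorem}\label{thm:B}
For every $(M,g)$ and every $G$, the Riemann--Hilbert correspondence extends to a continuous surjection $\overline\Xi:\Xv\to\BM$.
\end{theorem}

The literal generalization of \cite[Thm.\ 1.1]{HWZ} would have $\Xl$ in place of $\Xv$. The next result decides for which simply connected groups it holds.

\begin{theorem}\label{thm:C}
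Let $G$ be simply connected.
\begin{enumerate}
\item If $G$ is a product of copies of $\SL_2(\C)$, then for every $(M,g)$ the Riemann--Hilbert correspondence extends to a continuous surjection $\Xl\to\BM$.
\item There is a closed Riemannian surface $\Sigma$ of genus two with the following property. For every other $G$, and every Riemannian product $M=\Sigma\times M'$ with $M'$ closed (possibly a point), there is no continuous extension $\Xl\to\BM$.
\end{enumerate}
\end{theorem}

Thus \cite[Thm.\ 1.1]{HWZ} holds for $\SL_2(\C)$ in all dimensions, and its literal analogue fails for $\SL_N(\C)$, $N\ge3$, in every dimension $n\ge2$. The reason is that lengths of loops see only pairs of flags, while harmonic maps also see triples. Section \ref{sec:app} draws a consequence for the Hitchin fibration.

We now describe earlier work. In rank one, compactness was proved for $n=3,4$ by Taubes \cite{Tau1,Tau2}; see also \cite{WZ,Park}. The comparison with $\R$--trees begins with Daskalopoulos, Dostoglou and Wentworth \cite{DDW1,DDW2}. More recently, Chen and He studied a non-Archimedean Hitchin map for $\SL_2$ over surfaces \cite{CH1}, and disproved the non-existence conjecture on $S^3$ stated in \cite{HWZ}; see \cite{CH2}. In higher rank, large solutions have been analyzed on Riemann surfaces \cite{Moc,LTW,SS} and on K\"ahler manifolds \cite{He}, where the spectral data are holomorphic. For harmonic maps into Euclidean buildings, codimension two regularity is due to Gromov--Schoen \cite{GS} and Breiner--Dees--Mese \cite{BDM}; see also \cite{BD}. The real spectrum compactification \cite{BIPP} is another refinement of $\Xl$. To our knowledge, no compactness theorem for $[\phi]$ in the uniform topology was known in higher rank without a complex structure on $M$, or in rank one for general $M$ with $n\ge5$.

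The new analytic difficulty is that eigenvalues of $\phi$ can collide at points where $\phi$ is large, so it is not enough to control $|\phi|$ near its zeros. In Section \ref{sec:holder} we prove energy decay directly, using a null Lagrangian built from the functional calculus of one component of $\phi$. Section \ref{sec:forms} studies the limits. Section \ref{sec:norms} replaces harmonic maps to trees by families of non-Archimedean norms, and proves a uniqueness theorem for them. Sources of individual ideas are indicated where they are used. We do not address smooth convergence off the singular set, rectifiability of that set, or a higher rank version of the leaf space in \cite[Thm.\ 1.2]{HWZ}.

\section{The Morgan--Shalen compactification, valuations, and length functions}\label{sec:alg}

In this section we define $\Xv$ and $\Xl$, and attach representations over valued fields to their boundary points. Every finite dimensional representation $\pi$ of $G$ is given a $K$--invariant Hermitian metric. We fix a faithful one, $\pi_0$, and use it to define the norm on $\fp$.

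\subsection{The two compactifications}
Let $\cR$ be the countable ring of functions on $\cX$ generated by all $\rho\mapsto\tr\pi\rho(\gamma)$. Put $\vartheta(\rho)=(\log(|f(\rho)|+2))_{f\in\cR}$. Let $\ell_\rho(\gamma)\in\fa$ be the Jordan projection of $\rho(\gamma)$. The highest weight of an irreducible $\pi$, evaluated on $\ell_\rho(\gamma)$, is the logarithm of the spectral radius of $\pi\rho(\gamma)$. Finally put $R(\rho)=1+\|\phi\|_{L^2}$. The following comparison is standard (cf.\ \cite{DDW1}).

\begin{lemma}\label{lem:size}
The function $R$ is proper. Each coordinate of $\vartheta(\rho)$ and of $\ell_\rho$ is bounded by a multiple of $R(\rho)$. There is a finite set $F\subset\Gamma$ such that
$$R(\rho)\le C\max_{\gamma\in F}\log(|\tr\pi_0\rho(\gamma)|+2)\le C'\big(1+\max_{\gamma\in F}|\ell_\rho(\gamma)|\big).$$
\end{lemma}
\begin{proof}
The Bochner formula gives $\Delta|\phi|^2\ge-C|\phi|^2$, so $\sup|\phi|\le CR$. Parallel transport around a fixed loop therefore has norm at most $e^{CR}$. This proves the first two assertions.

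For the third, fix a finite symmetric generating set, and conjugate $\pi_0\rho$ so that the tuple of its generators has minimal norm $m$. The tuples of norm one that have minimal norm in their conjugacy class form a compact set, which misses the null cone. Conjugation invariants are generated by the traces of finitely many words $w$ \cite{Pro}. By homogeneity, $m\le C\max_w|\tr w|^{1/|w|}$. By \cite[Prop.\ 2.6.1]{KS} there is a $\pi_0\rho$--equivariant map from $\tM$ to the symmetric space with Lipschitz constant at most $C(1+\log m)$. The harmonic map minimizes energy, so $R\le C(1+\log m)$.
\end{proof}

Let $\cX^+$ be the one-point compactification of $\cX$. Define $\Xv$ and $\Xl$ as the closures of the images of
$$\rho\mapsto(\rho,[\vartheta(\rho)])\in\cX^+\times\mathbb P(\R^{\cR}),\qquad \rho\mapsto(\rho,[1:\ell_\rho])\in\cX^+\times\mathbb P(\R\oplus\fa^\Gamma).$$
By Lemma \ref{lem:size}, both are compact and metrizable. A divergent sequence $\rho_i$ converges in $\Xv$ if and only if $\vartheta(\rho_i)/R_i$ has a non-zero pointwise limit for some $R_i\to\infty$. It converges in $\Xl$ if and only if the same holds for $\ell_{\rho_i}/R_i$. In both cases $R_i/R(\rho_i)$ is bounded above and below by positive constants.

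\subsection{Limits over valued fields}\label{sub:field}
Fix a non-principal ultrafilter $\omega$ and scales $R_i\to\infty$. On the ring of complex sequences with $|a_i|\le e^{O(R_i)}$, put $|(a_i)|=\lim_\omega|a_i|^{1/R_i}$. The quotient by the sequences of absolute value zero is the Robinson field $\KK$ (see \cite{Par2}). It is a complete non-Archimedean field, and it contains $\C$ with the trivial absolute value. If $R(\rho_i)=O(R_i)$, then the matrices $\pi\rho_i(\gamma)$, written in unitary frames at a base point, define a representation $\pi\rho_\omega$ of $\Gamma$ over $\KK$.

\begin{lemma}\label{lem:amalg}
Suppose that $\vartheta(\rho_i)/R_i$ and $\vartheta(\rho_i')/R_i'$ have the same non-zero limit $\vartheta_\infty$. Then the corresponding fields $\KK,\KK'$ embed isometrically in a complete valued field over which $\pi\rho_\omega$ and $\pi\rho'_\omega$ have the same character, for every $\pi$.
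\end{lemma}
\begin{proof}
For $f\in\cR$ we have $\vartheta_\infty(f)=\max(0,\log|f(\rho_\omega)|)$. If $\vartheta_\infty(f_0)>0$, then
$$\log|f(\rho_\omega)|=\lim_{m\to\infty}\big(\vartheta_\infty(ff_0^m)-m\vartheta_\infty(f_0)\big),$$
and likewise for $\rho'_\omega$. So $f(\rho_\omega)\mapsto f(\rho'_\omega)$ extends to an isometry between closed subfields of $\KK$ and $\KK'$. Two complete extensions of a complete valued field embed in a common one, because their completed tensor product is non-zero and so has non-empty spectrum \cite[Thm.\ 1.2.1]{Ber}.
\end{proof}

\section{A uniform H\"older estimate}\label{sec:holder}

In this section we prove the estimates of Theorem \ref{thm:A}. We work on a Hermitian bundle of rank $N$, with a unitary connection $\nabla$ of curvature $F$ and a $1$--form $\phi$ with values in Hermitian endomorphisms. We assume
\begin{equation}\label{eq:vector}
F_{ab}=-[\phi_a,\phi_b],\qquad \nabla_a\phi_b=\nabla_b\phi_a,\qquad \nabla_a\phi_a=0 .
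\end{equation}
A solution of \eqref{eq:main} gives such data in each representation of $G$. Repeated indices are summed, $\Delta=\nabla_a\nabla_a$, and $\la A,B\ra=\operatorname{Re}\tr(AB^*)$. Constants $c$ depend only on $n$ and $N$, while $C$ may also depend on $(M,g)$.

\subsection{Monotonicity}
The following notion will also apply to the limiting objects.

\begin{definition}
Let $Q,S$ be non-negative symmetric $2$--tensors, with $Q\in C^0\cap W^{1,2}_{loc}$ and $S\in L^1_{loc}$. Write $q=\tr Q$ and $\cE=\tr S$. The pair is \emph{admissible} if, in the weak sense,
\begin{gather}
\dv Q=\tfrac12dq,\qquad \tfrac12\Delta Q=S+\tfrac12(\Ric\circ Q+Q\circ\Ric),\label{eq:adm1}\\
|\nabla Q|^2\le4q\cE,\qquad (\partial_Xq)^2\le4q\,S(X,X)\quad\text{for all }X.\label{eq:adm2}
\end{gather}
\end{definition}

Sums of admissible pairs are admissible, by Cauchy--Schwarz. Fix $R\ge1+\|\phi\|_{L^2}$, put $\psi=\phi/R$, and define
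$$Q_{ab}=\la\psi_a,\psi_b\ra,\qquad S_{ab}=\la\nabla_a\psi_d,\nabla_b\psi_d\ra+R^2\la[\psi_a,\psi_d],[\psi_b,\psi_d]\ra .$$
Commuting derivatives in \eqref{eq:vector} gives
\begin{equation}\label{eq:boch}
\Delta\psi_b=R^2[\psi_a,[\psi_a,\psi_b]]+\Ric_{ab}\psi_a .
\end{equation}
Since $\nabla\psi$ is symmetric and trace free, and $[\psi_a,\cdot\,]$ is self-adjoint, $(Q,S)$ is admissible. Here $q=|\psi|^2$ and $\cE=|\nabla\psi|^2+R^2|[\psi,\psi]|^2$, where $|[\psi,\psi]|^2=\sum_{a,b}|[\psi_a,\psi_b]|^2$.

\begin{lemma}\label{lem:poho}
For an admissible pair and almost every small $r$, with $\nu$ the outward unit normal,
$$\int_{\partial B_r}\cE=\frac{n-2}r\int_{B_r}\cE+2\int_{\partial B_r}S(\nu,\nu)+O\Big(\int_{B_r}\big(q+\sqrt{q\cE}+r\cE\big)\Big).$$
\end{lemma}
\begin{proof}
The tensor $T=Q-\frac12qg$ is divergence free, and $S-\frac12\cE g=\frac12\Delta T+\Ric*Q$. Commuting $\dv$ with $\Delta$ gives
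$$|\dv(S-\tfrac12\cE g)|\le C(|Q|+|\nabla Q|)\le C(q+\sqrt{q\cE}).$$
Contract $S-\frac12\cE g$ with the radial field $r\partial_r$, whose covariant derivative is $g+O(r^2)$, and apply the divergence theorem.
\end{proof}

For the pair defined by $\psi$, put $\Theta(r)=r^{2-n}\int_{B_r(x)}\cE$. The trace of \eqref{eq:adm1} reads $\frac12\Delta q=\cE+O(q)$. The mean value inequality gives $q\le C$, and testing against a cutoff function gives $\Theta\le C$. Lemma \ref{lem:poho} then yields, for $s<r$,
\begin{equation}\label{eq:mono}
\Theta(r)-\Theta(s)=2\int_{B_r\setminus B_s}d(x,\cdot)^{2-n}S(\nu,\nu)+O(r^2).
\end{equation}

\subsection{Decay of the energy}
The next proposition is the main step. The grouping of eigenvalues in its proof is modelled on the theory of multivalued Dirichlet minimizers \cite{DS}.

\begin{proposition}\label{prop:decay}
There are $\eta<1$ and $\kappa\in(0,\frac14]$, depending only on $n$ and $N$, and $r_0=r_0(M,g,N)>0$, such that
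$$\Theta(r/2)\le\eta\,\Theta(r)+Cr^{2\kappa}\qquad\text{whenever }R^{-1/2}\le r\le r_0 .$$
\end{proposition}
\begin{proof}
By the \L ojasiewicz inequality there is $\kappa\in(0,\frac14]$ such that, on bounded sets of $n$--tuples $A$ of Hermitian $N\times N$ matrices, the distance from $A$ to the commuting tuples is $O(|[A,A]|^{2\kappa})$. Put $\theta^2=\Theta(r)+r^{2\kappa}$.

\emph{Step 1: rescaling.} Use normal coordinates at $x$, dilated so that $B_r(x)$ becomes the unit ball $B\subset\R^n$. In this proof $\psi_a$ denotes the components of $\psi$ in the undilated coordinates, so $|\psi|\le C$. The symbol $\nabla_a$ denotes the bundle connection in the dilated coordinates, acting on each component, and integrals are Euclidean. Then $\nabla_a\psi_b=\nabla_b\psi_a$ and $|\nabla_a\psi_a|\le Cr^2(1+|\nabla\psi|)$. For $r_0$ small,
\begin{equation}\label{eq:small}
\int_B|\nabla\psi|^2\le c\theta^2,\qquad \int_B|[\psi,\psi]|^2\le \frac{c\,\Theta(r)}{(Rr)^2}\le Cr^2 .
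\end{equation}
Fix a radial function $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Testing the equation for $q$ against $\chi$, and using \eqref{eq:mono}, we get
\begin{gather}
2^{2-n}\Theta(r/2)\le-\int_B\partial_a\chi\,\la\psi_b,\nabla_a\psi_b\ra+Cr^2,\label{eq:flux}\\
\int_{B\setminus B_{1/2}}|\nabla_\nu\psi|^2\le cD,\qquad D:=\Theta(r)-\Theta(r/2)+Cr^2.\label{eq:radial}
\end{gather}

\emph{Step 2: a nearby commuting tuple with large gaps.} Let $d$ be the quotient metric on tuples modulo unitary conjugation. Parallel transport shows that $d(\psi(y),\psi(y'))$ is at most the integral of $|\nabla\psi|$ along the segment $[y,y']$. The usual proof of the Poincar\'e inequality therefore gives
$$\iint_{B\times B}d(\psi(y),\psi(y'))^2\le c\theta^2.$$
By \eqref{eq:small} we can choose $y_0$ with $\|d(\psi,\psi(y_0))\|_{L^2}\le c\theta$ and $|[\psi,\psi](y_0)|\le Cr$. There is a commuting tuple $\Lambda^0$ within distance $Cr^{2\kappa}\le\theta$ of $\psi(y_0)$. Put $p=2n/(n-1)>2$. The function $d(\psi,\Lambda^0)$ has gradient at most $|\nabla\psi|$, so the Sobolev inequality gives $\|d(\psi,\Lambda^0)\|_{L^p}\le c\theta$.

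Let $1=m_0<\dots<m_{N^2}$, with $m_{l+1}\ge2m_l$, be constants to be chosen in terms of $n$ and $N$. The joint eigenvalues of $\Lambda^0$ are $N$ points of $\R^n$. For some $l$, none of their mutual distances lies in $(m\theta,m'\theta]$, where $m=m_l$ and $m'=m_{l+1}$. Being at distance at most $m\theta$ is then an equivalence relation on these points. Replace each joint eigenvalue by a fixed representative of its class. We obtain a commuting tuple $\Lambda$ whose distinct joint eigenvalues $\lambda_j$ are more than $m'\theta$ apart, and
$$\delta:=d(\psi,\Lambda)\quad\text{satisfies}\quad\|\delta\|_{L^p}\le cm\theta .$$

\emph{Step 3: a commuting approximation of $\psi$.} Choose a unit vector $X\in\R^n$ with $|\lambda_j-\lambda_k|\le c|X\cdot(\lambda_j-\lambda_k)|$ for all $j,k$. This is possible because each pair excludes only a thin band on the sphere. The numbers $t_j=X\cdot\lambda_j$ are at least $\beta:=m'\theta/c$ apart. Choose a smooth map $\zeta:\R\to\R^n$, with values in the convex hull of the $\lambda_j$, such that $|\zeta'|\le c$ and $\zeta=\lambda_j$ on $[t_j-\beta/3,t_j+\beta/3]$. With $\psi_X=X_a\psi_a$, define
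$$\hat\psi_b=\zeta_b(\psi_X),\qquad w=\psi-\hat\psi .$$
The map $A\mapsto\zeta(A)$ commutes with conjugation, is $c$--Lipschitz in the Hilbert--Schmidt norm, and sends $\Lambda_X$ to $\Lambda$. Hence $|w|\le c\delta$ and $|\nabla\hat\psi|\le c|\nabla\psi|$. We claim that for all indices $a,b,d$,
\begin{equation}\label{eq:cross}
\int_B|\la\nabla_d\hat\psi_a,w_b\ra|\le cm(m/m')^{p/2-1}\theta^2+Cr .
\end{equation}
The set $\{\delta>\beta/4\}$ has measure at most $(cm/m')^p$. By H\"older's inequality it contributes at most the first term.

At any other point, each eigenvalue $\mu_i$ of $\psi_X$ is within $\beta/4$ of some $t_j$. In an eigenbasis of $\psi_X$, the $(i,k)$ entry of $\nabla\hat\psi_a$ is that of $\nabla\psi_X$ times the divided difference of $\zeta_a$ at $\mu_i,\mu_k$. It therefore vanishes unless $|\mu_i-\mu_k|\ge\beta/2$. For such entries,
$$(w_b)_{ik}=(\psi_b)_{ik}=\frac{[\psi_X,\psi_b]_{ik}}{\mu_i-\mu_k}.$$
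So the integrand is at most $c\beta^{-1}|\nabla\psi|\,|[\psi,\psi]|$. By \eqref{eq:small} and $\beta\ge\theta/c$, its integral is at most $Cr$. This proves \eqref{eq:cross}.

\emph{Step 4: the null Lagrangian.} Substitute $\psi_b=w_b+\hat\psi_b$ in the first slot of \eqref{eq:flux}. Since $\chi$ is radial, \eqref{eq:radial} bounds the contribution of $w$ by $cm\theta\sqrt D$. For the other term, put $\Upsilon_{ab}(t)=\int_0^t(\zeta_a'\zeta_b-\zeta_b'\zeta_a)$ and
$$\Omega_{ab}=\la\hat\psi_b,\psi_a\ra-\la\hat\psi_a,\psi_b\ra+\tr\Upsilon_{ab}(\psi_X).$$
Computing in an eigenbasis of $\psi_X$ gives $\partial_b\tr\Upsilon_{ab}(\psi_X)=\la\nabla_b\hat\psi_a,\hat\psi_b\ra-\la\nabla_b\hat\psi_b,\hat\psi_a\ra$. Together with $\nabla_a\psi_b=\nabla_b\psi_a$, this shows
$$\la\hat\psi_b,\nabla_a\psi_b\ra=\partial_b\Omega_{ab}+\la\hat\psi_a,\nabla_b\psi_b\ra-\la\nabla_b\hat\psi_b,w_a\ra+\la\nabla_b\hat\psi_a,w_b\ra .$$
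Multiply by $\partial_a\chi$ and integrate. The first term gives zero because $\Omega$ is antisymmetric. The second gives $O(r^2)$, and the last two are bounded by \eqref{eq:cross}. Thus
$$\Theta(r/2)\le cm\theta\sqrt D+cm(m/m')^{p/2-1}\theta^2+Cr ,$$
where $c$ does not depend on the $m_l$. Choose the $m_l$ inductively so that $cm_l(m_l/m_{l+1})^{p/2-1}\le\frac14$. With $c'=c^2m_{N^2}^2$ we get $\Theta(r/2)\le\frac12\theta^2+c'D+Cr$. Hence
$$(1+c')\Theta(r/2)\le(\tfrac12+c')\Theta(r)+Cr^{2\kappa}.\qedhere$$
\end{proof}

\begin{theorem}\label{thm:morrey}
There is $\alpha=\alpha(n,N)>0$ such that, for all $x\in M$ and $r\le r_0$,
$$\int_{B_r(x)}\cE\le Cr^{n-2+2\alpha},\qquad|\nabla\psi|\le CR^{1-\alpha},\qquad|[\psi,\psi]|\le CR^{-\alpha}.$$
\end{theorem}
\begin{proof}
Increasing $R$ by a bounded factor, we may assume $R\ge r_0^{-2}$. Choose $\alpha>0$ with $2\alpha<\kappa$ and $2^{-4\alpha}>\eta$. Iterating Proposition \ref{prop:decay} gives $\Theta(r)\le Cr^{4\alpha}$ for $r\ge R^{-1/2}$. For $R^{-1}\le r\le R^{-1/2}$, formula \eqref{eq:mono} then gives $\Theta(r)\le CR^{-2\alpha}\le Cr^{2\alpha}$.

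Differentiating \eqref{eq:boch} and using $F_{ab}=-R^2[\psi_a,\psi_b]$, we find $|\Delta\nabla\psi|\le CR^2|\nabla\psi|+C$. The mean value inequality on balls of radius $1/R$ gives
$$|\nabla\psi|^2\le C(R^2\Theta(1/R)+1)\le CR^{2-2\alpha}.$$
On such a ball, $|[\psi,\psi]|$ therefore oscillates by at most $CR^{-\alpha}$, and its mean square is at most $C\Theta(1/R)$. So $|[\psi,\psi]|\le CR^{-\alpha}$. Finally $\cE\le CR^{2-2\alpha}$, which gives $\Theta(r)\le Cr^{2\alpha}$ for $r\le1/R$ as well.
\end{proof}

Apply this to a solution of \eqref{eq:main} in the representation $\pi_0$. In a local frame of $TM$, the distance from $[\psi]$ to any fixed point of $\fp^n/K$ has gradient at most $|\nabla\psi|+C$. Morrey's lemma now bounds $[\psi]$ in $C^\alpha$. This proves the estimates in Theorem \ref{thm:A}.

\section{Multivalued harmonic 1-forms and the analytic compactification}\label{sec:forms}

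In this section we bound the singular set of a multivalued harmonic form and finish the proof of Theorem \ref{thm:A}.

\subsection{Multivalued harmonic 1-forms}
An \emph{$N$--valued $1$--form} $v$ assigns to each point an unordered $N$--tuple of covectors, with repetitions allowed. If $v$ is continuous, then near any point $x_0$ it splits into \emph{clusters}, one for each distinct value at $x_0$.

\begin{definition}\label{def:harm}
An $N$--valued $1$--form is \emph{harmonic} if it is locally H\"older continuous and, near every point, the sum of the values in each cluster is closed and coclosed. A section $v$ of $(T^*M\otimes\fa)/W$ is a \emph{$W$--valued harmonic $1$--form} if, for every representation $\pi$ of $G$, the multivalued form $\pi(v)$ obtained by applying the weights of $\pi$ is harmonic.
\end{definition}

The clusters of a harmonic $v$ are harmonic. So is the mean $\bar v$ of its values, and so is $v-\bar v$. A point is \emph{regular} if the number of distinct values is constant near it. There $v$ consists of smooth harmonic forms $v_1,\dots,v_N$. The non-regular points form the closed \emph{singular set} $Z(v)$.

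\begin{lemma}\label{lem:adm}
Let $v$ be harmonic. Put $Q=\sum_jv_j\otimes v_j$. Put $S_{ab}=\sum_j\la\nabla_av_j,\nabla_bv_j\ra$ off $Z(v)$, and $S=0$ on $Z(v)$. Then $(Q,S)$ is admissible.
\end{lemma}
\begin{proof}
We use induction on $N$. The case $N=1$ is the computation of Section \ref{sec:holder}. The pair of $v$ is the pair of $v-\bar v$ plus $N$ times the pair of $\bar v$, so we may assume $\bar v=0$. Every point of $\{q>0\}$ then has at least two clusters, so the pair is admissible on $\{q>0\}$ by induction. On $\{q=0\}$ we have $S=0$.

Let $\eta_\epsilon=\eta(q/\epsilon)$, where $\eta$ is smooth, non-decreasing, $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Test $\frac12\Delta q=\cE+O(q)$ against $\eta_\epsilon\chi^2$, for a cutoff function $\chi$. Since $\nabla q\cdot\nabla\eta_\epsilon\ge0$,
$$\int\eta_\epsilon\chi^2\cE\le\int\eta_\epsilon|\chi||\nabla\chi||\nabla q|+C\le\tfrac12\int\eta_\epsilon\chi^2\cE+C .$$
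So $\cE\in L^1_{loc}$. Next, $\eta_\epsilon Q\to Q$ uniformly and $|\nabla(\eta_\epsilon Q)|\le C\sqrt{q\cE}$. Hence $Q\in W^{1,2}_{loc}$, and $\nabla Q=0$ almost everywhere on $\{q=0\}$. This gives all the first order conditions.

Finally, test the second equation of \eqref{eq:adm1} against $\eta_\epsilon$ times a smooth tensor. The extra term is at most $C\int|\nabla\eta_\epsilon||\nabla Q|\le C\int_{\{\epsilon<q<2\epsilon\}}\cE$, which tends to zero.
\end{proof}

In particular $\nabla v\in L^2_{loc}$, so for $G=\SL_2(\C)$ the non-zero $W$--valued harmonic $1$--forms are $\mathbb Z/2$ harmonic $1$--forms in the sense of \cite{Tau1,HWZ}.

\subsection{The singular set}
The next proof follows the method of Almgren's frequency function and dimension reduction; compare \cite{GL,GS,Tau3}.

\begin{theorem}\label{thm:codim}
The singular set of a harmonic $N$--valued $1$--form has Hausdorff dimension at most $n-2$.
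\end{theorem}
\begin{proof}
We may assume that the domain is connected, that $\bar v=0$, and that $q\not\equiv0$. By induction on $N$, applied to clusters, the claim holds on $\{q>0\}$. It remains to bound the dimension of $\{q=0\}$.

\emph{Step 1: frequency.} For small balls about a point $x$, put
$$H=\int_{\partial B_r}q,\qquad I=\tfrac12\int_{B_r}\Delta q,\qquad\cN=\frac{rI}H .$$
Since $\Delta q\ge-Cq$, we have $\int_{B_r}q\le CrH$. Hence $\int_{B_r}\cE=I+O(rH)$ and $\cN\ge-Cr^2$. Differentiating and using Lemma \ref{lem:poho},
$$H'=\tfrac{n-1}rH+2I+O(rH),\qquad I'=\tfrac{n-2}rI+2\int_{\partial B_r}S(\nu,\nu)+O(H+r|I|).$$
By \eqref{eq:adm2}, the quadratic form $\mathcal Q(X,t)=S(X,X)-t\,\partial_Xq+t^2q$ is non-negative. Also $r^{-2}\int_{\partial B_r}\mathcal Q(r\nu,\cN)=\int_{\partial B_r}S(\nu,\nu)-I^2/H$. So wherever $H>0$,
\begin{equation}\label{eq:freq}
\cN'=\frac2{rH}\int_{\partial B_r}\mathcal Q(r\nu,\cN)+O(r(1+|\cN|)),\qquad(\log r^{1-n}H)'=\frac{2\cN}r+O(r).
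\end{equation}
Thus $e^{Cr^2}(1+\cN)$ is non-decreasing. The second identity then shows that $H$ cannot reach zero as $r$ decreases to a positive value. So the interior of $\{q=0\}$ is closed, hence empty, and $H>0$ always.

Fix a compact set $Y\subset\{q=0\}$. On $Y$ the limit $\cN(x,0)$ lies in a fixed interval $[\mu_0,\mu_1]$, where $\mu_0>0$ is a H\"older exponent for $v$. Given $\epsilon>0$, countably many of the sets
$$Y(\mu,s)=\{x\in Y:|\cN(x,r)-\mu|\le\epsilon\text{ for }0<r\le s\},\qquad\mu\in[\mu_0,\mu_1],\quad0<s<1,$$
cover $Y$.

\emph{Step 2: approximation by planes.} Fix $\delta>0$. We claim that if $\epsilon$ is small, then for $x\in Y(\mu,s)$ and $r\le\epsilon s$, the set $Y(\mu,s)\cap B_r(x)$ lies within $\delta r$ of an $(n-2)$--plane through $x$ in normal coordinates.

Otherwise take counterexamples with $\epsilon_k\to0$ and with parameters $\mu$ converging to a limit, again called $\mu$. Dilate the balls to unit size, and normalize $q$ to have mean one on the unit sphere. We get pairs $(Q_k,S_k)$ for metrics converging to the Euclidean one. We also get points $y_k^0=0,y_k^1,\dots,y_k^{n-1}$ of the dilated sets, converging to $y^0=0$ and linearly independent vectors $y^1,\dots,y^{n-1}$ in the closed unit ball.

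By \eqref{eq:freq}, the mean of $q_k$ on $\partial B_r(0)$ tends to $r^{2\mu}$. So $\cE_k$ is bounded in $L^1_{loc}$, and $Q_k$ is bounded in $L^\infty_{loc}\cap W^{1,2}_{loc}$. Pass to an $L^2_{loc}$ limit $Q_\infty$.

Now integrate the first identity of \eqref{eq:freq} about $y_k^j$ over $0<r<4$. The frequency varies there by at most $2\epsilon_k$, and $H\le Cr^{n-1}$. Hence
$$\int_{B_2}\mathcal Q_k(y-y^j,\mu)\,dy\to0\qquad(0\le j\le n-1).$$
Since $S_k(y^j,y^j)=\mathcal Q_k(y^j,0)\le2\mathcal Q_k(y,\mu)+2\mathcal Q_k(y-y^j,\mu)$, we get $\int_{B_2}S_k(y^j,y^j)\to0$. By \eqref{eq:adm1}, $Q_\infty(y^j,y^j)$ is a non-negative harmonic function on $B_2$. Its spherical means about $0$ tend to zero with the radius, so it vanishes.

Therefore $Q_\infty=q_\infty\,\xi\otimes\xi$ for a constant unit covector $\xi$. The equation $\dv Q_\infty=\frac12dq_\infty$ then forces $q_\infty$ to be constant on $B_2$. This contradicts the means $r^{2\mu}$, and the claim follows.

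\emph{Step 3: covering.} By the claim, $Y(\mu,s)\cap B_r(x)$ is covered by $c\delta^{2-n}$ balls of radius $4\delta r$ centered in $Y(\mu,s)$. Iterating gives $\dim Y\le\log(c\delta^{2-n})/\log(1/4\delta)$. Let $\delta\to0$.
\end{proof}

\subsection{The compactification $\BM$}\label{sub:BM}
\begin{proof}[End of the proof of Theorem \ref{thm:A}]
By Arzel\`a--Ascoli, a subsequence of $[\psi_i]=[\phi_i]/R_i$ converges uniformly to a H\"older section $v$ with $\|v\|_{L^2}=1$. By Theorem \ref{thm:morrey}, $v$ takes values in the commuting tuples, that is, in $(T^*M\otimes\fa)/W$.

Fix $\pi$ and write $\psi$ for $\pi(\psi_i)$. On commuting Hermitian tuples, the quotient metric equals the matching distance between joint spectra (Hoffman--Wielandt). So $\pi(v)$ is H\"older. Near a point $x_0$, choose a vector field $X$ that separates the clusters of $\pi(v)$. On a fixed neighborhood and for large $i$, the spectrum of $\psi(X)$ splits into corresponding groups with uniform gaps. Let $P_j$ be their spectral projections. The blocks $P_k(\nabla P_j)P_k$ vanish, and
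\begin{equation}\label{eq:proj}
|\nabla P_j|\le C(1+|\nabla\psi|),\qquad|P_j\psi P_k|\le C|[\psi,\psi]|\le CR_i^{-\alpha}\quad(j\ne k).
\end{equation}
The $1$--form $\tr(P_j\psi)$ converges uniformly to the sum of the $j$th cluster. Its covariant derivative is $\tr(P_j\nabla\psi)+\tr((\nabla P_j)\psi)$. The first term is symmetric and trace free. The second is $O(R_i^{-\alpha}(1+|\nabla\psi|))$, which tends to zero in $L^2$. So the limit is weakly closed and coclosed, hence smooth, and $\pi(v)$ is harmonic.

Finally let $x_0\notin Z(\pi_0(v))$, and fix a representative of $v(x_0)$ in $T^*_{x_0}M\otimes\fa$. Each weight of $\pi_0$ must send a nearby representative of $v(x)$ to the corresponding smooth sheet of $\pi_0(v)$. The weights span $\fa^*$, so these representatives form a closed and coclosed $\fa$--valued form. Theorem \ref{thm:codim} completes the proof.
\end{proof}

\begin{definition}\label{def:BM}
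The space $\BM$ is the closure of the image of $\cM$ in $\cX^+\times C^0(M,\mathcal B)$ under $(A,\phi)\mapsto(\rho,[\phi]/R(\rho))$.
\end{definition}

By Theorem \ref{thm:A}, $\BM$ is compact and metrizable, and its boundary consists of $W$--valued harmonic $1$--forms of unit norm. For $\SL_2(\C)$ a limit $\pm v$ is determined by $v\otimes v$, so when $n=3$ we recover the compactification of \cite{HWZ}.

\section{Harmonic norms}\label{sec:norms}

In this section we show that a limit form depends only on the character of the limit representation over $\KK$.

\subsection{Definitions}
Let $V$ be a finite dimensional vector space over a complete non-Archimedean field of characteristic zero. A basis $(s_j)$ \emph{splits} a norm if $\|\sum a_js_j\|=\max|a_j|\|s_j\|$. A norm is \emph{split} if it has such a basis. Split norms induce split norms on subspaces and quotients. They also induce norms on exterior powers and on extensions of scalars; these constructions are monotone in the norm, and each splitting basis induces a splitting basis. See \cite[\S1]{BE}. The split norms form a Euclidean building \cite{Par1}, so the following is a concrete form of harmonic map to a building.

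\begin{definition}
Let $\Gamma$ act linearly on $V$. A \emph{harmonic norm} on $V$ is a family of split norms $\|\cdot\|_x$, $x\in\tM$, with the following properties.
\begin{enumerate}
\item $\|\gamma s\|_{\gamma x}=\|s\|_x$ and $\|s\|_y\le e^{Cd(x,y)}\|s\|_x$.
\item There is a closed invariant set $Z$ with $\mathcal H^{n-1}(Z)=0$ such that each point outside $Z$ has a connected neighborhood $U$ on which one basis $(s_j)$ splits all the norms, and the functions $f_j(x)=\log\|s_j\|_x$ are harmonic.
\end{enumerate}
Its \emph{differential} is the multivalued form $\{df_j\}$, defined off $Z$.
\end{definition}

For $x,y\in U$, the sum of the $m$ largest of the numbers $f_j(y)-f_j(x)$ is
\begin{equation}\label{eq:relspec}
\log\sup\{\|s\|_y/\|s\|_x:0\ne s\in\Lambda^mV\}.
\end{equation}
So the differential does not depend on the basis. Exterior powers, direct sums and extensions of scalars of harmonic norms are harmonic.

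\begin{lemma}\label{lem:max}
Let $b$ be a Lipschitz function on $\tM$ with $\Gamma$--invariant differential, and suppose that $b$ is subharmonic off a closed set $Z$ with $\mathcal H^{n-1}(Z)=0$. Then $b$ is harmonic. If $b$ is invariant, it is constant.
\end{lemma}
\begin{proof}
Locally there are cutoff functions that vanish near $Z$, tend to $1$ almost everywhere, and have gradients tending to zero in $L^1$. Hence $b$ is subharmonic everywhere. Its Laplacian descends to a non-negative measure on $M$ of total mass zero.
\end{proof}

We will also use the following consequence of the strong maximum principle. If the maximum of finitely many harmonic functions on a connected open set is harmonic, then it equals one of them.

\subsection{Uniqueness of the differential}
\begin{lemma}\label{lem:sub}
Let $V$ carry a harmonic norm and let $V'\subset V$ be an invariant subspace. The induced norms on $V'$ and $V/V'$ are harmonic. On each set $U$ as above, their functions $f_j$ form complementary subfamilies of those of $V$.
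\end{lemma}
\begin{proof}
Let $s$ span the top exterior power of $V'$. On $U$, write $s=\sum_Ia_Is_I$ in terms of wedge products $s_I$ of basis vectors. Then
$$\log\|s\|_x=\max_I\Big(\log|a_I|+\sum_{i\in I}f_i(x)\Big).$$
The group acts on $s$ by a character, so this function is harmonic by Lemma \ref{lem:max}. Hence a single $I$ attains the maximum on all of $U$.

The space $V'$ has a basis $s_i'=s_i+\sum_{j\notin I}c_{ij}s_j$, $i\in I$, where $c_{ij}=\pm a_{(I\setminus i)\cup j}/a_I$. Maximality of $I$ gives $|c_{ij}|e^{f_j}\le e^{f_i}$ on $U$. So the linear map that sends $s_i$ to $s_i'$ for $i\in I$, and fixes the other $s_j$, is an isometry of every $\|\cdot\|_x$, $x\in U$. The new basis therefore splits these norms with the same functions, and it is adapted to $V'$.
\end{proof}

\begin{theorem}\label{thm:unique}
Harmonic norms on two representations with the same character have the same differential.
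\end{theorem}
\begin{proof}
The two representations have the same composition factors. By Lemma \ref{lem:sub}, it suffices to compare two harmonic norms $\|\cdot\|$ and $\|\cdot\|'$ on one representation $V$.

Let $U$ be a set on which both split, with functions $f_j$ and $f_j'$, and fix $x,y\in U$. For $t>0$, the family $\max(\|\cdot\|,t\|\cdot\|')$ is the restriction to the diagonal of a harmonic norm on $V\oplus V$. By Lemma \ref{lem:sub}, it splits on $U$ with functions chosen among the $f_j$ and the $f_j'+\log t$. So the numbers \eqref{eq:relspec} for this family take finitely many values as $t$ varies. They are continuous in $t$, hence constant.

At $x$ and $y$ the family equals $\|\cdot\|$ for small $t$, and $t\|\cdot\|'$ for large $t$. Thus $\{f_j(y)-f_j(x)\}=\{f_j'(y)-f_j'(x)\}$ with multiplicities. Letting $y\to x$, we find that $\{df_j(X)\}=\{df_j'(X)\}$ for every vector $X$. Hence $\{df_j\}=\{df_j'\}$.
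\end{proof}

\subsection{From flat connections to harmonic norms}
The use of paths along which the sheets stay ordered is taken from \cite{KNPS}.

\begin{proposition}\label{prop:limit}
Suppose that $R_i\to\infty$, that $R(\rho_i)=O(R_i)$, and that $[\phi_i]/R_i\to v$ uniformly. Then $\pi\rho_\omega$ carries a harmonic norm with $Z$ the preimage of $Z(\pi(v))$, and with differential $\pi(v)$.
\end{proposition}
\begin{proof}
Write $\psi=\pi(\phi_i)/R_i$. The representation $\pi\rho_i$ acts on the space of flat sections over $\tM$, which are the solutions of $\nabla s=R_i\psi s$. A vector of $\pi\rho_\omega$ is represented by a sequence $s^{(i)}$ of flat sections. Put
$$\|s\|_x=\lim_\omega|s^{(i)}(x)|^{1/R_i}.$$
A sequence of bases that are orthonormal at $x$ splits this norm. Property (1) holds because $|\psi|\le C$. By Theorem \ref{thm:codim}, $\mathcal H^{n-1}(Z)=0$.

Let $x_0\notin Z$. Near $x_0$ the distinct sheets of $\pi(v)$ are $df_1,\dots,df_k$, with $f_j$ harmonic, $f_j(x_0)=0$, and multiplicities $m_j$. In coordinates centered at $x_0$, choose a short vector $X$, and order the sheets so that $df_1(X)<\dots<df_k(X)$. For $x$ in a small ball $U$ about $x_0$, consider the broken segment from $-X$ through $x$ to $X$. Along it, $\dot f_{j+1}-\dot f_j\ge c_0>0$, with $c_0$ independent of $x$.

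Let $P_j$ be the projections of Section \ref{sub:BM}. Then $P_j\psi-df_j\,P_j\to0$ uniformly. Also $\nabla P_j=o(R_i)$, by \eqref{eq:proj} and Theorem \ref{thm:morrey}. For a flat section $s$, therefore,
$$\tfrac{d}{dt}|P_js|^2=2R_i\dot f_j|P_js|^2+o(R_i)|s|^2$$
along these paths. Fix $\epsilon>0$, and put $a=\sum_{l<j}|P_ls|^2$ and $b=\sum_{l\ge j}|P_ls|^2$. At a time when $a=\epsilon b>0$, we have $\dot a-\epsilon\dot b\le(-2c_0\epsilon+o(1))R_ib$, which is negative for large $i$. So the inequality $a\le\epsilon b$ persists forward in time. In the same way, $\sum_{l>j}|P_ls|^2\le\epsilon\sum_{l\le j}|P_ls|^2$ persists backward.

Choose an $m_j$--dimensional space $V_j$ of flat sections with $P_ls(-X)=0$ for $l<j$ and $P_ls(X)=0$ for $l>j$. It exists by counting linear conditions. For $s\in V_j$ we have shown that $|s-P_js|=o(1)|s|$ uniformly on $U$. Hence the spaces $V_j$ are asymptotically orthogonal at every point of $U$, and
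$$d\log|s|=R_i\la\psi s,s\ra/|s|^2=R_i(df_j+o(1))\qquad(0\ne s\in V_j).$$
Take bases of the $V_j$ that are orthonormal at $x_0$. Their union defines a basis over $\KK$ that splits $\|\cdot\|_x$ for all $x\in U$, with functions $f_j$.
\end{proof}

\section{Proofs of the main theorems}

In this section we prove Theorems \ref{thm:B} and \ref{thm:C}. Let $\overline\cX$ be $\Xv$ or $\Xl$, and consider the following statement.
\begin{itemize}
\item[$(*)$] If two sequences converge to the same boundary point of $\overline\cX$, and converge to $v$ and $v'$ in $\BM$, then $v=v'$.
\end{itemize}
If $(*)$ holds, the closure of the diagonal copy of $\cX$ in $\overline\cX\times\BM$ is the graph of a map. Both spaces are compact and Hausdorff, so this map is continuous. Its image is closed and dense, so it is surjective. Conversely, a continuous extension implies $(*)$.

\subsection{Proof of Theorem \ref{thm:B}}
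Take two sequences as in $(*)$, with scales $R_i,R_i'$ as in Lemma \ref{lem:amalg}. After passing to subsequences, $[\phi_i]/R_i\to av$ and $[\phi_i']/R_i'\to a'v'$ with $a,a'>0$. By Proposition \ref{prop:limit}, $\pi(av)$ and $\pi(a'v')$ are the differentials of harmonic norms on $\pi\rho_\omega$ and $\pi\rho_\omega'$. Extend scalars as in Lemma \ref{lem:amalg}. Theorem \ref{thm:unique} and continuity then give $\pi(av)=\pi(a'v')$ on $M$, for every $\pi$.

Characters separate the $W$--orbits in $\exp\fa$. So $av(X)$ and $a'v'(X)$ are $W$--conjugate for every $X\in T_xM$. Since $T_xM$ is not a finite union of proper subspaces, one element of $W$ works for all $X$. Thus $av=a'v'$. Both $v$ and $v'$ have unit norm, so $v=v'$. \qed

\subsection{Proof of Theorem \ref{thm:C}(1)}
We adapt the use of minimal trees in \cite[\S6.1]{HWZ}. Choose scales so that $\ell_{\rho_i}/R_i$ and $\ell_{\rho_i'}/R_i'$ have the same non-zero limit. It suffices to show, in each factor $\SL_2(\C)$, that subsequential limits of $[\phi_i]/R_i$ and $[\phi_i']/R_i'$ agree. Let $\ell$ be the limiting length function of the factor. If $\ell\equiv0$, both limits vanish by Lemma \ref{lem:size}. Otherwise both are non-zero.

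The split norms of volume one on $\KK^2$ form an $\R$--tree $\mathcal T$, on which $\gamma$ has translation length $\max(0,\log|\tr\rho_\omega(\gamma)|)=\ell(\gamma)$ \cite{MS,Par1}. Proposition \ref{prop:limit} gives an equivariant Lipschitz map $u:\tM\to\mathcal T$. Off $Z$ it has the local form $\beta\circ f$, where $\beta$ is a geodesic, $f$ is harmonic, and $\pm df$ is the limit form. The second sequence gives $u':\tM\to\mathcal T'$ in the same way. By \cite[Cor.\ 2.3, Prop.\ 3.1, Thm.\ 3.7]{CM}, there are two cases.

\emph{Case 1: $\ell=|\mu|$ for a homomorphism $\mu:\Gamma\to\R$, and $\Gamma$ fixes an end of each tree.} Let $b$ be a Busemann function of the fixed end of $\mathcal T$. The function $b\circ u$ changes by $\pm\mu$ under $\Gamma$. Locally off $Z$, it is a maximum of functions $\pm f+\text{const}$. By Lemma \ref{lem:max} it is harmonic, so $df=\pm d(b\circ u)$. The limit form is therefore, up to sign, the harmonic $1$--form with periods $\mu$. The same holds for $u'$.

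\emph{Case 2: the minimal subtrees of $\mathcal T$ and $\mathcal T'$ are equivariantly isometric.} The distance from $u$ to the minimal subtree is invariant, and subharmonic off $Z$ by convexity. So it is constant. A positive constant would force $df\equiv0$, so the constant is zero. Hence $u$ and $u'$ map into the completion of one tree.

For two geodesic segments in a tree, $d(\beta(t),\beta'(t'))$ is a maximum of finitely many functions $\pm t\pm t'+\text{const}$. By Lemma \ref{lem:max}, $d(u,u')$ is constant. Locally, one of the functions $\pm f\pm f'$ is then constant, so $df=\pm df'$. \qed

\subsection{Proof of Theorem \ref{thm:C}(2)}
Solutions on $\Sigma$ pull back to solutions on $\Sigma\times M'$, so it suffices to violate $(*)$ on $\Sigma$.

\subsubsection{Triples of flags}
Let $T$ be the maximal torus with Lie algebra $\fa\otimes\C$. Let $U,U^-$ be the positive and negative maximal unipotent subgroups. Since $G$ is not a product of copies of $\SL_2(\C)$, we have $\dim U>\dim T$.

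For a dominant weight $\lambda$, let $\xi_\lambda\in V_\lambda$ be a highest weight vector and $\xi^\lambda$ its coefficient functional. Let $\varpi_j$ be the fundamental weights. Fix a principal homomorphism $\iota:\SL_2(\C)\to G$ compatible with $K$, $T$ and $U$. The element $h=d\iota(\mathrm{diag}(1,-1))\in\fa$ takes the value $2$ on each simple root. Let $\sigma$ and $u_0$ denote the matrices $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and also their images in $G$. Then $\sigma U\sigma^{-1}=U^-$, $\mathrm{Ad}_\sigma h=-h$, and $\sigma^2$ is central.

The functions
$$\Delta_j(k,k')=\xi^{\varpi_j}(\sigma k^{-1}k'\xi_{\varpi_j})$$
are regular and $G$--invariant on $(G/U)^2$. They are all non-zero exactly when $k^{-1}k'\in UT\sigma U$. We then call $k,k'$ \emph{opposite}. In that case the $\Delta_j(k,k')$ determine the double coset $Uk^{-1}k'U$, and hence also the $\Delta_j(k',k)$. Configurations in $G/U$ are studied in \cite{FG}; we need only the following fact.

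\begin{lemma}\label{lem:flags}
There are dominant weights $\lambda_1,\lambda_2,\lambda_3$, an invariant linear form $\Phi$ on $\bigotimes_aV_{\lambda_a}$, a sequence of numbers $s\to\infty$, and a corresponding sequence of triples $(k_1,k_2,k_3)\in G^3$, such that:
\begin{enumerate}
\item for $a\ne b$, the numbers $\Delta_j(k_a,k_b)$ are non-zero and constant along the sequence;
\item in any fixed representation, $\|k_a^{\pm1}\|$ is bounded by a power of $s$;
\item $|\Phi(\bigotimes_ak_a\xi_{\lambda_a})|\ge s/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the triples $(1,\sigma,u\sigma)$ with $u\in U$. The values of the $\Delta_j$ on the pairs $(k_1,k_2)$ and $(k_1,k_3)$ are non-zero and independent of $u$. The values $\Delta_j(\sigma,u\sigma)$ are $\dim T$ polynomials on the affine space $U$, and they are non-zero at $u_0$. Their common level set through $u_0$ has positive dimension, so it is unbounded. Let $u$ tend to infinity in this set, and put $s=\|\pi_0(u)\|$. Then (1) and (2) hold.

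Let $\Omega\subset(G/U)^3$ be the set where $\Delta_*=\prod_j\Delta_j(k_1,k_2)\Delta_j(k_1,k_3)$ is non-zero. By the Bruhat decomposition, the map
$$G\times T\times T\times U\to\Omega,\qquad(k,t,t',u)\mapsto(kU,\ kt\sigma U,\ kut'\sigma U)$$
is an isomorphism. So each matrix entry of $\pi_0(u)$ is an invariant regular function on $\Omega$. After multiplication by a power of $\Delta_*$, which is constant along our sequence, it extends to $(G/U)^3$. Since $\C[G/U]=\bigoplus_\lambda V_\lambda^*$, the extension is a finite sum of functions of the form in (3). One of the summands satisfies (3) along a subsequence.
\end{proof}

\subsubsection{The surface and the two sequences}
Take three flat cylinders $C_a=(\R/2\mathbb Z)\times[0,1]$, $a\in\mathbb Z/3$, with coordinates $(x,y)$. For $x\in[0,1]$ and $y\in\{0,1\}$, glue $(x,y)\in C_a$ to $(-x,y)\in C_{a+1}$. The result is a Riemann surface $\Sigma$ of genus two, whose flat metric has four cone points of angle $3\pi$. Give $\Sigma$ any smooth conformal metric.

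Collapse the sets $\{y=0\}$ and $\{y=1\}$, and each horizontal circle. This maps $\Sigma$ onto a graph with two vertices and three edges, one for each $C_a$. Given triples $(k_a)$ and $(l_a)$ in $G$ and a number $\tau>1$, consider the flat bundle on the graph whose transport along the $a$th edge, in the direction of increasing $y$, is
$$g_a=l_a\,\tau^h\,\sigma\,k_a^{-1},\qquad\text{so that}\qquad g_a^{-1}=k_a\,\tau^h\,\sigma^{-1}\,l_a^{-1}.$$
Pulling back to $\Sigma$ and passing to the semisimplification gives a point of $\cX$.

Put $\tau=s^m$, with $m$ so large that the $k_a^{\pm1}$ of Lemma \ref{lem:flags} have norm $O(\tau^{1/4})$ in all the $V_{\varpi_j}$ and $V_{\lambda_b}^*$. Let $\mu_a$ be the highest weight of $V_{\lambda_a}^*$, so that $\mu_a(h)=\lambda_a(h)$. Choose a non-zero invariant linear form $\Psi$ on $\bigotimes_aV_{\lambda_a}^*$; one exists by complete reducibility. We define two sequences, and use the scales $\log\tau$ for both.
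\begin{itemize}
\item For $\rho_\tau$, take $(k_a)=(l_a)=(1,\sigma,u_0\sigma)$.
\item For $\rho'_\tau$, take the triples $(k_a)$ of Lemma \ref{lem:flags}, and a fixed pairwise opposite triple $(l_a)$ with $\Psi(\bigotimes_al_a\xi_{\mu_a})\ne0$. A generic triple has these properties.
\end{itemize}

\subsubsection{The length functions agree}
Suppose that $\gamma\in\Gamma$ projects to a cyclically reduced loop with $|\gamma|>0$ edges. Up to conjugacy, its holonomy is a product of $|\gamma|$ copies of $\tau^h$, alternating with factors $\sigma k_b^{-1}k_a$ or $\sigma^{-1}l_b^{-1}l_a$, where $a\ne b$. In $V_{\varpi_j}$ we have
$$\tau^h=\tau^{\varpi_j(h)}(\Pi+E),\qquad \Pi=\xi_{\varpi_j}\otimes\xi^{\varpi_j},\qquad\|E\|\le\tau^{-2}.$$
Each intermediate factor $L$ has norm $O(\tau^{1/2})$, and $\Pi L\Pi$ is a fixed non-zero multiple of $\Pi$. Expand the trace. Each $E$ is adjacent to at most two factors $L$, so every term containing an $E$ is $O(\tau^{-1})$. Hence the trace is $\tau^{|\gamma|\varpi_j(h)}$ times a number with a non-zero limit.

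The spectral radius of a matrix $A$ of size $N$ is comparable to $\max_{1\le i\le N}|\tr A^i|^{1/i}$. Applying the above to the powers of $\gamma$, we get
\begin{equation}\label{eq:len}
\lim\frac{\ell_{\rho_\tau}(\gamma)}{\log\tau}=\lim\frac{\ell_{\rho'_\tau}(\gamma)}{\log\tau}=|\gamma|\,h .
\end{equation}
This also holds when $|\gamma|=0$. So the two sequences converge to the same boundary point of $\Xl$.

\subsubsection{The limit form of $\rho_\tau$}
The sequence $\rho_\tau$ factors through $\iota$, so we first work in $\SL_2$. In $\KK$ we have $|\tau|=e$. Trivialize the flat $\KK^2$--bundle over $C_a$ by its fiber at $y=0$, and define
$$\|k_a(z_1,z_2)\|_{(x,y)}=\max\big(|z_1|e^{-y},\,|z_2|e^{y}\big).$$
Since $\C$ is trivially valued, this is the standard maximum norm on the fiber at $y=0$, for each $a$. In the trivialization by the fiber at $y=1$, it is given by the same formula with $1-y$ in place of $y$. So these norms fit together to a Lipschitz family.

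Along an arc where $C_a$ meets $C_b$ at $y=0$, the vectors $k_a(1,0)$ and $k_b(1,0)$ form a basis of $\C^2$ that splits the norms on both sides. Their logarithmic norms are $(-y,y)$ on $C_a$ and $(y,-y)$ on $C_b$. These functions are harmonic across the arc. The same holds at $y=1$.

We have constructed a harmonic norm with differential $\pm dy$. By Proposition \ref{prop:limit} and Theorem \ref{thm:unique}, $\pm dy$ is the limit form of the $\SL_2$ sequence. Hence $[\phi_\tau]/\log\tau\to h\,dy$.

\subsubsection{The limit form of $\rho'_\tau$ is different}
Suppose that $(*)$ holds. Then $[\phi'_\tau]/\log\tau\to t\,h\,dy$ along a subsequence, for some $t>0$. We show that $t\le1$ and that $t>1$.

Let $\gamma$ be the loop that goes up $C_1$ along $x=\frac12$ and down $C_2$ along $x=-\frac12$. It is a straight closed line of flat length $2$ that avoids the cone points, and $|\gamma|=2$. Consider the harmonic norm given by Proposition \ref{prop:limit} for $V_{\varpi_1}$. Along a lift of $\gamma$, the logarithm of the norm of any non-zero vector is locally a maximum of affine functions, hence convex. For a suitable local basis vector its initial slope is $t\varpi_1(h)$. So the spectral radius of $\gamma^{-1}$ over $\KK$ is at least $e^{2t\varpi_1(h)}$. By \eqref{eq:len} it equals $e^{2\varpi_1(h)}$. Thus $t\le1$.

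Next choose three paths from a common point of $\{y=0\}$ to a common point of $\{y=1\}$. The $a$th path crosses $C_a$ vertically and is otherwise horizontal. Regard $\Phi$ as an invariant vector in $\bigotimes_aV_{\lambda_a}^*$. For any flat $G$--bundle, with transports $g_a$ along these paths, put
$$f=\Psi\big((g_1\otimes g_2\otimes g_3)\Phi\big).$$
This does not depend on the frames at the endpoints, so it is a regular function on $\cX$. Put $d=\sum_a\lambda_a(h)$.

The logarithm of the norm of a transport is at most the integral, along the path, of the largest eigenvalue of $\phi'_\tau$ evaluated on the velocity. Each of our paths has $\int|dy|=1$. So uniform convergence gives
$$\limsup\frac{\log|f(\rho'_\tau)|}{\log\tau}\le td .$$
On the other hand, $\xi^{\mu_a}\circ\sigma$ is a $U$--fixed vector of $V_{\lambda_a}$, hence a non-zero multiple of $\xi_{\lambda_a}$. Expanding $\tau^h$ as before, we find, for a constant $c_1\ne0$,
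$$f(\rho'_\tau)=\tau^d\Big(c_1\,\Psi\big(\textstyle\bigotimes_al_a\xi_{\mu_a}\big)\,\Phi\big(\bigotimes_ak_a\xi_{\lambda_a}\big)+O(\tau^{-1})\Big).$$
By Lemma \ref{lem:flags}(3), $|f(\rho'_\tau)|\ge\tau^{d+1/m}/C$ for large $\tau$. So $td\ge d+1/m$, and $t>1$. This contradiction proves Theorem \ref{thm:C}(2). \qed

\section{Application to the Hitchin fibration}\label{sec:app}

Let $M$ be a closed Riemann surface. Let $p_j$ be homogeneous generators, of degrees $d_j$, of the invariant polynomials on the Lie algebra of $G$. The Hitchin map sends $\rho$ to the tuple of holomorphic differentials $\mathrm{Hit}(\rho)=(p_j(\phi^{1,0}))_j$. Let $\mathbb S$ be the sphere of non-zero tuples, modulo the action of $\R_{>0}$ with weights $d_j$.

\begin{corollary}
If $\rho_i$ converges to a boundary point of $\Xv$, then the class of $\mathrm{Hit}(\rho_i)$ converges in $\mathbb S$, and the limit depends only on that boundary point. For $\Sigma$ and $G$ as in Theorem \ref{thm:C}(2), the same statement for $\Xl$ is false.
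\end{corollary}
\begin{proof}
If $[\phi_i]/R(\rho_i)\to v$ uniformly, then $p_j(\phi_i^{1,0})/R(\rho_i)^{d_j}\to p_j(v^{1,0})$. By Chevalley's theorem these limits determine $v^{1,0}$ modulo $W$, and hence $v=2\operatorname{Re}v^{1,0}$. So they define a continuous injection $\partial\BM\to\mathbb S$. Now apply Theorems \ref{thm:B} and \ref{thm:C}(2).
\end{proof}

\end{document}
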